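\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\XX}{\mathbb X}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Vf}{\mathcal V}
\newcommand{\Nf}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Identifiability and optimal estimation of nonreversible diffusions observed at a fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

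\begin{document}
\maketitle

\begin{abstract}
We study a multidimensional elliptic diffusion, not assumed reversible, which is observed with a fixed time lag of arbitrary length. We prove that the law of the observations determines the diffusion matrix, and determines the drift up to a Killing vector field. This holds on every closed manifold, where we list all diffusions that share a given one-step transition probability, and so solve the aliasing problem there. In noncompact spaces it holds under growth conditions on the drift, which cover the heavy-tailed multivariate Student diffusions. As an application, we estimate both coefficients from one nonstationary trajectory. On the torus of dimension $d\ge2$, the minimax rate near generic coefficients of H\"older smoothness $s>2$ is shown to be $n^{-s/(2s+4+d)}$.
\end{abstract}

\section{Introduction}

This paper concerns the Markov process $X$ in a $d$-dimensional state space which solves the equation
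\begin{equation}\label{sde}
\dd X_t=b(X_t)\,\dd t+\sqrt{2a(X_t)}\,\dd W_t,\qquad t\ge0,
\end{equation}
and is observed only at the times $0,\Delta,\ldots,n\Delta$. The lag $\Delta>0$ is fixed and need not be small. We ask whether such data determine $a$ and $b$ as $n\to\infty$, and at what rate.

For $d=1$, affine $b$ and quadratic $a$, equation \eqref{sde} defines the \emph{Kolmogorov--Pearson diffusions}; see \cite{FS}. Kulik and Leonenko \cite{KL} proved ergodicity and mixing bounds for a heavy-tailed member of this class, the Fisher--Snedecor diffusion. They used these bounds to estimate its parameters under an arbitrary initial law. Their estimator of the mean reversion rate is built from the logarithm of an empirical autocorrelation. This step breaks down for the multivariate analogues of these processes \cite{FL,PSD}, and the obstacle is common to all methods. The data carry information only about $P_\Delta=e^{\Delta L}$, where $L$ is the generator, and an operator has many logarithms.

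The question of which generators share the same $P_\Delta$ is known as the \emph{aliasing problem}. For linear equations it was studied by Phillips \cite{Ph} and by Hansen and Sargent \cite{HSa}. In that case neither the drift nor the diffusion matrix is determined in general. Hansen and Scheinkman \cite{HSc} observed that there is no aliasing within the class of \emph{reversible} processes, because a positive self-adjoint operator has only one self-adjoint logarithm.

The nonparametric theory has been built on this observation. Scalar diffusions were identified spectrally in \cite{HST}. Their minimax rates were found by Gobet, Hoffmann and Rei\ss\ \cite{GHR}, and Bayesian procedures were studied in \cite{NS}. In several dimensions, Nickl \cite{Ni} and Alberti, Barnes, Jambhale and Nickl \cite{ABJN} obtained stability estimates and convergence rates for the reversible generators $\dv(f\nabla\,\cdot\,)$ in a bounded domain, with a scalar $f$ that is known near the boundary. For $d\ge2$, however, reversibility is exceptional. We know of no earlier identification theorem or minimax rate for general nonreversible diffusions at an arbitrary lag.

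Our main result is that aliasing can come only from a continuous symmetry. Under a growth condition on the irreversible part of the drift, $P_\Delta$ determines $a$. Under a mild further assumption, it determines $b$ up to a Killing field of the metric $a^{-1}$ (Theorem \ref{t1}). Both assumptions are automatic on a closed manifold. There the diffusions with a given $P_\Delta$ correspond exactly to the logarithms of one element of a compact Lie group (Theorem \ref{t2}). Both assumptions also hold for the multivariate Student diffusions. The linear Gaussian counterexamples lie exactly at the endpoint that the growth condition excludes.

The proof does not use the spectrum of $L$, which for heavy-tailed diffusions is not discrete. If $e^{\Delta L_1}=e^{\Delta L_2}$, then the function $z\mapsto e^{zL_1}e^{-zL_2}$ is formally entire and periodic. After a frequency cutoff it grows slowly along the imaginary axis. Periodicity and the Phragm\'en--Lindel\"of principle then force slow growth along the real axis. At high frequencies this is incompatible with $a_1\ne a_2$.

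Finally, we turn to estimation, with an arbitrary initial law as in \cite{KL}. We construct a consistent estimator of $a$ which requires no moment assumptions (Theorem \ref{t4}). On the torus we prove a Lipschitz stability estimate (Theorem \ref{t3}) and find the minimax rate for both coefficients (Theorem \ref{t5}). If the coefficients are known on some open set, however small, the rate is uniform over a H\"older ball. If they are entirely unknown, we prove it on an open dense subset of the ball. Some restriction is needed in that case, because the drift of a symmetric diffusion is not identifiable.

\section{Preliminaries}

The state space $\XX$ is a connected smooth $d$-dimensional manifold without boundary, for instance a domain in $\RR^d$ or the torus $\TT^d=\RR^d/\ZZ^d$. By a \emph{generator} we mean an operator given in local coordinates by
\begin{equation}\label{gen}
Lf=\sum_{i,j}a^{ij}\partial_i\partial_jf+\sum_ib^i\partial_if,
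\end{equation}
with real coefficients of class $C^2$ and a symmetric positive definite matrix $a(x)$, whose diffusion does not explode. Its transition operators are denoted by $P_t$. For $t>0$ they have positive densities. By interior Schauder estimates \cite{LSU}, they map the bounded measurable functions continuously into $C^2(\XX)$, endowed with convergence on compact sets. The letters $C,c$ denote positive constants which may change from line to line.

We write $\Gamma(f)=\sum a^{ij}\partial_if\,\partial_j\bar f$ and identify vector fields with first order operators. The matrix $a^{-1}$ defines a Riemannian metric, and $|v|_a^2=\langle a^{-1}v,v\rangle$. A vector field is a \emph{Killing field} if its local flow consists of isometries. For a map $\phi$ we put $T_\phi f=f\circ\phi$.

\begin{dfn}
Two generators are \emph{aliases} of each other if they have the same $P_\Delta$.
\end{dfn}

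Let $m$ be a measure on $\XX$, not necessarily finite, with a positive $C^1$ density, also denoted by $m$. Put $\dv_mv=m^{-1}\dv(mv)$. Every generator can be written as
\begin{equation}\label{split}
Lf=\dv_m(a\nabla f)+vf,\qquad v^i=b^i-m^{-1}\sum_j\partial_j(ma^{ij}).
\end{equation}
The first term is symmetric in $L^2(m)$, and $v$ is the irreversible part of the drift. We denote by $\|\cdot\|$ the norm of the complex space $L^2(m)$. The space $\Vf$ is the completion of $C_c^\infty(\XX)$ in the norm given by $\|f\|_\Vf^2=\|f\|^2+\int\Gamma(f)\,\dd m$.

\begin{dfn}
A generator is \emph{$m$-admissible} if, for some $C$ and some $\gamma\in[0,1)$,
\begin{equation}\label{adm}
\bigl\|\,|v|_a\,f\bigr\|\le C\|f\|_\Vf^{\gamma}\,\|f\|^{1-\gamma},\qquad f\in C_c^\infty(\XX).
\end{equation}
\end{dfn}

Condition \eqref{adm} holds with $\gamma=0$ when $|v|_a$ is bounded. In particular, it holds for every generator and every $m$ when $\XX$ is compact.

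\section{Main results}

All proofs are given in Section \ref{sproofs}.

\subsection{Operators with a common exponential}

Admissibility is used to confine the numerical range of the generator to a thin region.

\begin{prop}\label{p1}
Let $L$ be $m$-admissible. Then $P_t$ extends to an analytic semigroup on $L^2(m)$. Its generator, again denoted by $L$, has its domain in $\Vf$ and agrees with \eqref{gen} on $C_c^2(\XX)$. For all large $c$, the numerical range of $c-L$ is contained in a set
\begin{equation}\label{range}
\{x+iy:\ x\ge0,\ |y|\le C_0(1+x)^\rho\},\qquad 0<\rho<1.
\end{equation}
\end{prop}

In particular, $P_t$ is injective and has dense range, as is true of every analytic semigroup on a Hilbert space. The next statement is the main step of the paper.

\begin{prop}\label{p2}
Let $-A_1,-A_2$ generate strongly continuous contraction semigroups on a complex Hilbert space, and let the numerical ranges of $A_1,A_2$ lie in the set \eqref{range}. Let $T$ be a bounded operator such that
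\begin{equation}\label{inter}
e^{-A_1}T=Te^{-A_2}.
\end{equation}
Let $\alpha_1,\alpha_2\ge0$ and $0<\eps_n\to0$. Suppose that there are unit vectors $u_n\in\operatorname{Dom}(A_2)$ with $Tu_n\in\operatorname{Dom}(A_1)$ and
\[
\inf_n\|Tu_n\|>0,\qquad(\eps_nA_1-\alpha_1)Tu_n\to0,\qquad(\eps_nA_2-\alpha_2)u_n\to0 .
\]
Then $\alpha_1=\alpha_2$.
\end{prop}

\begin{cor}\label{c1}
Let $L_1,L_2$ be $m$-admissible. Let $\phi\colon O\to O'$ be a $C^2$ diffeomorphism between open sets of full measure such that $T_\phi$ is an isomorphism of $L^2(m)$. If $P^1_\Delta T_\phi=T_\phi P^2_\Delta$, then $\phi$ is an isometry from $(O,a_1^{-1})$ to $(O',a_2^{-1})$.
\end{cor}

\subsection{Identification of the coefficients}

\begin{theo}\label{t1}
Let $L_1,L_2$ be $m$-admissible generators such that $P^1_\Delta=P^2_\Delta$ for one $\Delta>0$.

1. (Diffusion matrix). We have $a_1=a_2$. Hence $K=L_1-L_2$ is a vector field.

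2. (Drift). Assume in addition one of the following:
\begin{itemize}
\item[(a)] $m$ is an invariant probability measure for both diffusions;
\item[(b)] the flow of $K$ is complete and $\dv_mK$ is bounded, as is always the case for compact $\XX$.
\end{itemize}
Then $K$ is a Killing field, and its flow commutes with $P_\Delta^1$.
\end{theo}

Thus, under (a) or (b), a metric without nonzero Killing fields excludes aliasing at every lag. On a closed (that is, compact) manifold the aliases can be listed. We write $\exp K$ for the time-one map of the flow of $K$.

\begin{theo}\label{t2}
Let $\XX$ be compact, and consider generators with smooth coefficients. Given such a generator $L$, let $G$ be the group of smooth diffeomorphisms $\phi$ with $T_\phi P_\Delta=P_\Delta T_\phi$.

1. The group $G$ is a compact Lie group of isometries. If $\mathfrak g$ denotes its Lie algebra of vector fields, then $L=\bar L+K_0$, where $K_0\in\mathfrak g$ and $\bar L$ is a generator which commutes with $G$.

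2. The aliases of $L$ are exactly the operators
\[
\bar L+K,\qquad K\in\mathfrak g,\quad\exp(\Delta K)=\exp(\Delta K_0).
\]
In particular, $P_\Delta$ determines $L$ if and only if $G$ is finite.
\end{theo}

\begin{rem}
If $\XX$ admits no nontrivial circle action, as is the case for surfaces of genus at least two, then $G$ is always finite. On such a manifold every smooth elliptic diffusion is determined by its transition probability at any single time.
\end{rem}

\subsection{Stability}\label{sstab}

In this subsection $\XX=\TT^d$, and $m$ is the Lebesgue measure. Fix a noninteger $s>2$ and $M>0$, and put
\begin{equation}\label{ball}
\Theta(s,M)=\{\theta=(a,b):\ \|\theta\|_{C^s}\le M,\ a\ge M^{-1}I\}.
\end{equation}
With the uniform topology this set is compact, and convergence in it implies convergence in $C^r$ for every $r<s$. Given a nonempty open set $U$ and a smooth $\theta_*$, we denote by $\Theta_U$ the set of $\theta\in\Theta(s,M)$ equal to $\theta_*$ on $U$.

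Let $e_k(x)=e^{2\pi ik\cdot x}$ and $w_k=(1+|k|)^{-d-1}$ for $k\in\ZZ^d$. We compare transition operators by means of
\[
\varrho(\theta,\theta')^2=\sum_kw_k\bigl\|(P_\Delta^\theta-P_\Delta^{\theta'})e_k\bigr\|_{H^2}^2,
\]
where $H^r$ denotes the $L^2$ Sobolev space of order $r$.

\begin{dfn}\label{dreg}
A point $\theta$ is \emph{regular} if
\begin{itemize}
\item[(i)] no nonzero Killing field has a flow which commutes with $P_\Delta^\theta$;
\item[(ii)] no two eigenvalues of $L^\theta$ differ by a nonzero integer multiple of $2\pi i/\Delta$.
\end{itemize}
\end{dfn}

\begin{rem}\label{rdense}
Condition (ii) is familiar from the linear theory \cite{Ph}. For a given $\theta$ it excludes only countably many lags.

For a given lag and $d\ge2$, regular points are dense, provided that both inequalities in \eqref{ball} are strict for some $\theta$. Indeed, smooth points with strict inequalities are then dense, by convexity and mollification. Metrics with trivial isometry group are dense in the $C^\infty$ topology \cite{Eb}, which gives (i). Multiplying $\theta$ by a suitable constant close to $1$ then gives (ii).
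\end{rem}

\begin{theo}\label{t3}
1. Every regular point of $\Theta(s,M)$ has a neighbourhood $\Nf$ such that
\begin{equation}\label{stab}
\|\theta-\theta'\|\le C\varrho(\theta,\theta')
\end{equation}
for all $\theta\in\Nf$ and $\theta'\in\Theta(s,M)$.

2. For every $\Delta>0$, inequality \eqref{stab} holds with one constant for all $\theta,\theta'\in\Theta_U$.
\end{theo}

\section{Examples and statistical applications}

\subsection{Examples}

\begin{ex}[Heavy-tailed diffusions]\label{e1}
Let $\XX=\RR^d$, let $b$ be globally Lipschitz, and let
\[
c(1+|x|^2)I\le a(x)\le C(1+|x|^2)I,\qquad|\nabla a(x)|\le C(1+|x|).
\]
For affine $b$ and quadratic $a$, these are multivariate Kolmogorov--Pearson diffusions of Student type. Let $m$ be the Lebesgue measure. The field $v$ in \eqref{split} grows at most linearly, so $|v|_a$ is bounded. The difference of two drifts is Lipschitz, so it satisfies (b). Both statements of Theorem \ref{t1} therefore apply to any two members of this class.

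The Killing field cannot be dropped from the conclusion. If $d=2$, $a=(1+|x|^2)I$ and $b=-\kappa x$, then adding $2\pi\Delta^{-1}(-x_2,x_1)$ to the drift does not change $P_\Delta$.
\end{ex}

\begin{ex}[Sharpness of the condition $\gamma<1$]
Let $m$ be the standard Gaussian measure on $\RR^d$, and let $a\ge cI$. Integration by parts gives $\|(1+|x|)f\|\le C\|f\|_\Vf$. By the H\"older inequality, \eqref{adm} holds with a given $\gamma\in[0,1]$ whenever $|v(x)|\le C(1+|x|)^\gamma$.

For $\gamma=1$, Theorem \ref{t1} fails. The following instance is of the kind considered in \cite{HSa}. Let $d=2$ and, for $r$ close to $1$,
\[
R=\frac{2\pi}{\Delta}\begin{pmatrix}0&r\\-1/r&0\end{pmatrix},\qquad b(x)=(R-I)x,\qquad a=I-\frac{R+R^\top}2 .
\]
Then $m$ is invariant and $v(x)=\frac12(R-R^\top)x$. Since $e^{\Delta R}=I$, the law $P_\Delta(x,\cdot)$ is Gaussian with mean $e^{-\Delta}x$ and covariance $(1-e^{-2\Delta})I$. It does not depend on $r$, although $a$ does.
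\end{ex}

\begin{ex}[Additive noise on the torus]
Let $\XX=\TT^d$, $a=I$, and let $b$ be smooth. The Killing fields are the constant ones. If $K\in\mathfrak g$, then $b(\cdot+tK)$ is the drift of an alias. Hence $b(\cdot+tK)-b$ is constant, and it vanishes because its mean is zero. It follows that the aliases have $a=I$ and the drifts $b+k/\Delta$, where $k\in\ZZ^d$ and $(k\cdot\nabla)b=0$.
\end{ex}

\subsection{Estimation of the coefficients}

Put $Y_i=X_{i\Delta}$. The law $\mu$ of $Y_0$ is arbitrary. Each estimator below minimizes a continuous random function over a compact metric space, and we always take a measurable minimizer.

First let $\Theta$ be a family of generators on $\XX$ which is compact for $C^2$ convergence of the coefficients on compact sets. Let $(f_k)$ be dense in the unit ball of the real space $C_0(\XX)$. Let $\widetilde\theta_n=(\widetilde a_n,\widetilde b_n)$ minimize over $\Theta$ the function
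\begin{equation}\label{ls}
\theta\mapsto\sum_{k\ge1}2^{-k}\,\frac1n\sum_{i=1}^n\bigl(f_k(Y_i)-P_\Delta^\theta f_k(Y_{i-1})\bigr)^2 .
\end{equation}

\begin{theo}\label{t4}
Assume that all members of $\Theta$ are admissible for one measure $m$, or that each is admissible for its own invariant probability measure. Let the observed diffusion belong to $\Theta$ and have an invariant probability measure. Then, for every initial law, $\widetilde a_n\to a$ locally uniformly, almost surely. If the diffusion has no other alias in $\Theta$, then also $\widetilde b_n\to b$ in the same sense.
\end{theo}

The first alternative covers compact families from Example \ref{e1}. The second covers compact families of ergodic reversible diffusions, including the Fisher--Snedecor diffusions.

To obtain rates, we return to the setting of Section \ref{sstab} and let $\Theta$ be either $\Theta(s,M)$ or $\Theta_U$. We use martingale estimating functions in the sense of \cite{BS},
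\[
Z_n^{k,l}(\theta)=\frac1n\sum_{i=1}^n\bigl(e_k(Y_i)-P_\Delta^\theta e_k(Y_{i-1})\bigr)\overline{e_l(Y_{i-1})}.
\]
Let $\widehat\theta_n$ minimize over $\Theta$ the function
\[
M_n(\theta)=\sum_{k\in\ZZ^d}w_k\sum_{|l|_\infty\le J}|Z_n^{k,l}(\theta)|^2,\qquad J=\lceil n^{1/(2s+4+d)}\rceil .
\]

\begin{theo}\label{t5}
1. (Upper bound). If $\Theta=\Theta(s,M)$, let $\Nf$ be the neighbourhood of a regular point given by Theorem \ref{t3}. If $\Theta=\Theta_U$, let $\Nf=\Theta_U$. Then
\[
\sup_{\theta\in\Nf}\ \sup_\mu E_\mu^\theta\|\widehat\theta_n-\theta\|^2\le Cn^{-2s/(2s+4+d)} .
\]

2. (Lower bound). Let $d\ge2$, and let $\theta_0$ be smooth and satisfy both inequalities in \eqref{ball} strictly. Let $\Nf_0$ consist of those points of a given neighbourhood of $\theta_0$ in $\Theta(s,M)$ which equal $\theta_0$ outside a given open cube. Then, for every initial law $\mu$,
\[
\liminf_{n\to\infty}\ n^{2s/(2s+4+d)}\inf_{a_n^*}\sup_{\theta\in\Nf_0}E^\theta_\mu\|a_n^*-a\|^2>0,
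\]
where the infimum is over all estimators based on $Y_0,\ldots,Y_n$. The same holds for $b$.
\end{theo}

\begin{rem}
In dimension one, the optimal rate for $a$ is $n^{-s/(2s+3)}$ \cite{GHR}. This suggests $n^{-s/(2s+2+d)}$ in general, but the true rate is slower. The reason is that for $d\ge2$ there are nonzero compactly supported symmetric matrix fields with zero divergence, and these are harder to detect.
\end{rem}

\section{Proofs}\label{sproofs}

\subsection{Proof of Proposition \ref{p1}}

Consider the form $\mathcal E(f,g)=\int\bigl(\sum a^{ij}\partial_if\,\partial_j\bar g-(vf)\bar g\bigr)\dd m$. Since $|vf|\le|v|_a\Gamma(f)^{1/2}$, condition \eqref{adm} gives
\[
\Bigl|\int(vf)\bar g\,\dd m\Bigr|\le C\|f\|_\Vf\|g\|_\Vf^\gamma\|g\|^{1-\gamma}.
\]
Hence $\mathcal E$ extends continuously to $\Vf$. Put $\rho=(1+\gamma)/2<1$. For all large $c$ and all $f\in\Vf$ with $\|f\|=1$,
\[
\Re\mathcal E(f,f)+c\ge\tfrac12\|f\|_\Vf^2,\qquad|\Im\mathcal E(f,f)|\le C\|f\|_\Vf^{2\rho}.
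\]
So the form is closed and sectorial. The associated operator $-L$ extends the differential operator on $C_c^2$, and $L$ generates an analytic semigroup \cite[Chapters VI and IX]{Ka}. The last two inequalities give \eqref{range}.

It remains to identify this semigroup with $P_t$. Exhaust $\XX$ by smooth relatively compact domains $D_n$ with exit times $\tau_n$; if $\XX$ is compact, take $D_n=\XX$. For $f\in C_c^\infty$ and large $c$, the function $u_n(x)=E_x\int_0^{\tau_n}e^{-ct}f(X_t)\,\dd t$ solves $(c-L)u_n=f$ in $D_n$ with zero boundary values. It is therefore the Galerkin approximation of $(c-L)^{-1}f$ in $H_0^1(D_n)$. These subspaces increase to a dense subspace of $\Vf$, so coercivity gives $u_n\to(c-L)^{-1}f$ in $\Vf$. Also $u_n\to\int_0^\infty e^{-ct}P_tf\,\dd t$ pointwise. Uniqueness of Laplace transforms completes the proof.

\subsection{Proof of Proposition \ref{p2}}

Fix an integer $k\ge3$ such that $q=k/(k-1)$ satisfies $\rho q<1$. For $\eps\in(0,1]$, put
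\[
B_j=\eps A_j,\qquad\delta=C_0\eps^{1-\rho},\qquad R=1/\eps .
\]
No constant in this proof depends on $\eps$. Since $\eps(1+x/\eps)^\rho\le\eps^{1-\rho}(1+x)$, the numerical range of $B_j$ lies in
\[
W=\{x+iy:\ x\ge0,\ |y|\le\delta(1+x)\}.
\]
Consequently $\|(\lambda-B_j)^{-1}\|\le1/\operatorname{dist}(\lambda,W)$ for $\lambda\notin W$; see \cite[Chapter V]{Ka}.

\medskip
\emph{Step 1: a frequency cutoff.} Put $\beta_0=\pi/(16k)$. Then
\begin{equation}\label{decay}
\Re\lambda^k\ge c(1+x)^k-C\qquad\text{for }\lambda=x+iy,\quad x\ge-\tfrac12,\quad|y|\le2\beta_0(1+x).
\end{equation}
Assume that $\eps$ is so small that $\delta\le\beta_0$. For $0<\beta\le\beta_0$, let $\mathcal C_\beta$ be the positively oriented boundary of the set $\{x\ge-\frac12,\ |y|\le(\delta+\beta)(1+x)\}$. Its distance from $W$ is at least $c\beta$. Define
\[
F_j(\zeta)=\frac1{2\pi i}\int_{\mathcal C_\beta}e^{-\lambda^k+\zeta\lambda}(\lambda-B_j)^{-1}\,\dd\lambda,\qquad\zeta\in\mathbb C .
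\]
By \eqref{decay} and the Cauchy theorem, $F_j$ is entire and does not depend on $\beta$. Taking $\beta=\beta_0$ and using the Young inequality, we get
\begin{equation}\label{order}
\|F_j(\zeta)\|\le C\exp(C|\zeta|^q).
\end{equation}
The identity $B_j(\lambda-B_j)^{-1}=\lambda(\lambda-B_j)^{-1}-I$ gives $B_jF_j=F_j'$. Therefore
\begin{equation}\label{shift}
e^{-tB_j}F_j(\zeta)=F_j(\zeta)e^{-tB_j}=F_j(\zeta-t),\qquad t\ge0 .
\end{equation}

For real $t$, choose $\beta=\beta_0/(1+|t|)$. On $\mathcal C_\beta$ we have $|e^{it\lambda}|\le\exp\{(\delta|t|+\beta_0)(1+x)\}$, and the resolvent is bounded by $C(1+|t|)$. So \eqref{decay} and the Young inequality give a much better bound on the imaginary axis:
\begin{equation}\label{imag}
\|F_j(it)\|\le C(1+|t|)\exp(C\delta^q|t|^q).
\end{equation}

Finally, let $\alpha\ge0$ and $u\in\operatorname{Dom}(B_j)$. Then $\alpha\in W$ and
\[
(\lambda-B_j)^{-1}u-(\lambda-\alpha)^{-1}u=(\lambda-\alpha)^{-1}(\lambda-B_j)^{-1}(B_j-\alpha)u .
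\]
Multiplying by $e^{-\lambda^k+\zeta\lambda}$ and integrating over $\mathcal C_{\beta_0}$, we obtain
\begin{equation}\label{quasi}
\|F_j(\zeta)u-e^{-\alpha^k+\zeta\alpha}u\|\le C\exp(C|\zeta|^q)\,\|(B_j-\alpha)u\| .
\end{equation}

\medskip
\emph{Step 2: periodicity and the Phragm\'en--Lindel\"of principle.} Put $G(\zeta)=F_1(-\zeta)TF_2(\zeta)$. By \eqref{shift} and \eqref{inter},
\[
G(\zeta+R)=F_1(-\zeta)e^{-A_1}TF_2(\zeta+R)=F_1(-\zeta)Te^{-A_2}F_2(\zeta+R)=G(\zeta).
\]
Hence \eqref{imag} controls $G$ on \emph{both} lines $\zeta=it$ and $\zeta=R+it$:
\begin{equation}\label{lines}
\log\|G(\zeta)\|\le C+2\log|1+\zeta|+C\delta^q|t|^q .
\end{equation}

We need a harmonic majorant for the last term. Since $1<q\le3/2$, the number $c_q=-\cos(q\pi/2)$ is positive. For the principal branch of the power, $-\Re(it)^q=c_q|t|^q$. Moreover, $-\Re(1+it)^q\ge\frac12c_q|t|^q-C_q$ for some $C_q>0$. By scaling, the harmonic function
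\[
h(\zeta)=C_qR^{q-1}\Re\zeta-\Re\zeta^q
\]
is at least $\frac12c_q|t|^q$ on both lines.

For a suitable $C_1$, the subharmonic function $\log\|G(\zeta)\|-2\log|1+\zeta|-C_1\delta^qh(\zeta)$ is thus at most $C$ on the boundary of the strip $0\le\Re\zeta\le R$, by \eqref{lines}. By \eqref{order}, it is bounded above by a polynomial in $|\zeta|$. The Phragm\'en--Lindel\"of principle shows that it is at most $C$ throughout the strip. The same reasoning applies to $G(-\zeta)$. Since $\delta^qR^{q-1}=C_0^q\eps^{1-\rho q}$, we conclude that
\begin{equation}\label{real}
\|G(x)\|\le C(1+|x|)^2\exp\bigl(C\eps^{1-\rho q}|x|\bigr),\qquad x\in[-R,R].
\end{equation}

\medskip
\emph{Step 3: passage to the limit.} Fix $x\in\RR$ and take $\eps=\eps_n$. By \eqref{order} and \eqref{quasi},
\[
G(x)u_n=e^{-\alpha_1^k-\alpha_2^k}\,e^{x(\alpha_2-\alpha_1)}\,Tu_n+o(1),\qquad n\to\infty .
\]
The exponential factor in \eqref{real} tends to $1$, because $\rho q<1$. Since $\inf\|Tu_n\|>0$, it follows that $e^{x(\alpha_2-\alpha_1)}\le C(1+|x|)^2$ for all real $x$. Therefore $\alpha_1=\alpha_2$.

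\subsection{Proof of Corollary \ref{c1}}

Put $A_j=\Delta(c-L_j)$, with the same large $c$ for $j=1,2$. By Proposition \ref{p1}, the operators $A_1,A_2$ and $T=T_\phi$ satisfy the assumptions of Proposition \ref{p2}.

Fix $x\in O$ and a smooth real function $\psi$. Choose $\chi_n\in C_c^\infty(O')$ with $\|\chi_n\|=1$ and with supports shrinking to $\phi(x)$. For fixed $n$, the function $u=\chi_ne^{i\psi/\sqrt\eps}$ satisfies
\[
\|\eps A_2u-\Delta\Gamma_2(\psi)u\|+\|\eps A_1Tu-\Delta\Gamma_1(\psi\circ\phi)Tu\|=O(\sqrt\eps),\qquad\eps\to0 .
\]
Choose $\eps_n\to0$ so that the left side tends to zero. The functions $\Gamma_2(\psi)$ and $\Gamma_1(\psi\circ\phi)$ are continuous, so Proposition \ref{p2} applies with
\[
\alpha_1=\Delta\Gamma_1(\psi\circ\phi)(x),\qquad\alpha_2=\Delta\Gamma_2(\psi)(\phi(x)).
\]
These numbers are therefore equal for all $x$ and $\psi$, which means that $\phi$ is an isometry.

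\subsection{Proof of Theorem \ref{t1}}

\emph{Statement 1} is Corollary \ref{c1} with $\phi$ equal to the identity.

\emph{Statement 2.} The field $K=v_1-v_2$ is of class $C^2$. Let $\phi_t\colon O_t\to O_{-t}$ be its local flow. We first check that the open sets $O_t$ have full measure and that $T_{\phi_t}$ is an isomorphism of $L^2(m)$. In case (b) this follows from the Liouville formula for the Jacobian.

In case (a), invariance gives $\int Kf\,\dd m=0$ for $f\in C_c^\infty$, so the local flow preserves $m$. The constant function $1=P^1_\Delta1$ lies in $\Vf$. Take $\chi_n\in C_c^\infty$ with $\chi_n\to1$ in $\Vf$. By \eqref{adm} and the Fatou lemma, $|K|_a\in L^2(m)$. A trajectory starting from $x\notin O_t$ leaves every compact set within time $|t|$, so the variation of $\chi_n$ along it is at least $|\chi_n(x)|$. Hence
\[
\int_{\XX\setminus O_t}|\chi_n|\,\dd m\le|t|\int|K\chi_n|\,\dd m\le|t|\,\bigl\||K|_a\bigr\|\Bigl(\int\Gamma(\chi_n)\,\dd m\Bigr)^{1/2}\to0 .
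\]
Thus $m(\XX\setminus O_t)=0$, and $T_{\phi_t}$ is unitary.

Write $P=P_\Delta^1=P_\Delta^2$. For $f\in C_c^2$ we have $L_jPf=PL_jf$ for $j=1,2$, and so $KPf=PKf$. Fix $t$ and $f\in C_c^2(O_{-t})$. For $r$ between $0$ and $t$, the function $f\circ\phi_r$, extended by zero, belongs to $C_c^2(\XX)$. The function $u(r,x)=P(f\circ\phi_r)(x)$ is continuously differentiable, and
\[
\partial_ru=PK(f\circ\phi_r)=Ku .
\]
So $u(t-r,\phi_r(x))$ does not depend on $r$ when $x\in O_t$. This gives $PT_{\phi_t}f=T_{\phi_t}Pf$, and by density $PT_{\phi_t}=T_{\phi_t}P$. Corollary \ref{c1}, with $L_1$ in both roles, shows that each $\phi_t$ is an isometry.

\subsection{Proof of Theorem \ref{t2}}

\emph{Statement 1.} By Corollary \ref{c1}, $G$ is a subgroup of the isometry group, and it is clearly closed. The isometry group of a closed Riemannian manifold is a compact Lie group acting smoothly \cite{MS}. The same is then true of $G$.

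By Theorem \ref{t1}, every alias of $L$ lies in $L+\mathfrak g$. For $\phi\in G$, the generator $T_\phi LT_\phi^{-1}$ is an alias of $L$. Its average with respect to the Haar probability measure,
\[
\bar L=\int_GT_\phi LT_\phi^{-1}\,\dd\phi,
\]
therefore lies in $L+\mathfrak g$, and it commutes with $G$.

\emph{Statement 2.} Every alias has the form $\bar L+K$ with $K\in\mathfrak g$. Since $\bar L$ commutes with $G$,
\[
e^{\Delta(\bar L+K)}=e^{\Delta\bar L}\,T_{\exp(\Delta K)} .
\]
The operator $e^{\Delta\bar L}$ is injective. Hence $\bar L+K$ is an alias of $\bar L+K_0$ exactly when $\exp(\Delta K)=\exp(\Delta K_0)$.

If $G$ is finite, then $\mathfrak g=\{0\}$ and $L$ is determined. Otherwise $K_0$ lies in the Lie algebra of a maximal torus of positive dimension. That algebra contains some $K'\ne0$ with $\exp(\Delta K')=\mathrm{id}$, and $L+K'$ is another alias.

\subsection{Proof of Theorem \ref{t3}}\label{sproof3}

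From now on we take $\Delta=1$ to shorten the notation, and write $P=P_1$. Fix $\sigma$ with $2<\sigma<\min(s,3)$. The following classical estimates hold uniformly over $\Theta(s,M)$. They follow from the Gaussian bounds of \cite{Ar} and from the Schauder and $L^2$ theories \cite{LSU}.
\begin{itemize}
\item[(P1)] For $t$ in a compact subset of $(0,\infty)$, the transition density satisfies $c\le p_t(x,y)\le C$. The functions $p_t(\cdot,y)$ and $\partial_tp_t(\cdot,y)$ are bounded in $C^{s+2}$.
\item[(P2)] For $0\le t\le1$, the operators $P_t$ are uniformly bounded on $C^\sigma$ and on $L^2$.
\item[(P3)] For a large fixed $\lambda$, the operators $(\lambda-L)^{-1}$ and $(\lambda-L^*)^{-1}$ are bounded from $L^2$ to $H^2$.
\end{itemize}
We also use the Duhamel formula
\begin{equation}\label{duh}
P_t'f-P_tf=\int_0^tP'_{t-r}(L'-L)P_rf\,\dd r,\qquad f\in C^\sigma .
\end{equation}

Let $\theta_n\to\theta$. By \eqref{duh}, (P2) and interpolation, $P_t^{\theta_n}f\to P_t^\theta f$ in $C^2$ for $f\in C^\sigma$. Together with (P1), this shows that $\varrho$ is bounded and continuous. Moreover, for $t>0$,
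\begin{equation}\label{weak}
g_n\to g\text{ weakly in }L^2\quad\Longrightarrow\quad\|P_t^{\theta_n}g_n-P_t^\theta g\|\to0 .
\end{equation}
Indeed, the sequence $P_t^{\theta_n}g_n$ is precompact by (P1). Since $\theta_n\to\theta$ in $C^2$, the adjoint semigroups converge strongly by the Trotter--Kato theorem, and this identifies the limit.

For a pair $\eta$ consisting of a symmetric matrix field and a vector field, let $Q_\eta$ be the operator \eqref{gen} with coefficients $\eta$. The idea of reading off coefficients from finitely many functions with spanning jets is taken from elliptic inverse problems; see \cite{BU}.

\begin{lem}\label{ljet}
For each $\theta\in\Theta(s,M)$ there are trigonometric polynomials $f_1,\ldots,f_N$ such that
\[
|\eta(x)|\le C\sum_{j=1}^N|Q_\eta Pf_j(x)|\qquad\text{for all }\eta\text{ and }x .
\]
\end{lem}

\begin{proof}
By compactness, there are smooth functions $g_1,\ldots,g_N$ whose jets $(\nabla^2g_j(x),\nabla g_j(x))$ span the space of all such pairs at every $x$. This property persists under small $C^2$ perturbations. It therefore suffices to approximate a smooth $g$ in $C^2$ by functions $Pf$.

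By (P2) and interpolation, $P_tg\to g$ in $C^2$ as $t\to0$. For fixed $t\in(0,1)$, the operator $P_{1-t}$ has dense range. Hence $P_{1-t}f$ can be made close to $g$ in $L^2$, with a trigonometric polynomial $f$. By (P1), $Pf$ is then close to $P_tg$ in $C^2$.
\end{proof}

Suppose that statement 1 or statement 2 fails. Then there are $\theta_n\to\theta$ and $\theta_n'\to\theta'$ with
\[
r_n=\|\theta_n'-\theta_n\|>0,\qquad\varrho(\theta_n,\theta_n')/r_n\to0 .
\]
In the first case $\theta$ is regular. In the second case all these points lie in $\Theta_U$.

By continuity, $\theta'$ is an alias of $\theta$. By Theorem \ref{t1}, they differ by a Killing field whose flow commutes with $P$. In the first case this field is zero, by Definition \ref{dreg}(i). In the second case its flow consists of isometries that fix $U$ pointwise, so it is zero as well. Thus $\theta'=\theta$.

\medskip
\emph{Step 1: linearization.} Passing to a subsequence, assume that $\eta_n=(\theta_n'-\theta_n)/r_n\to\eta$ weakly in $L^2$. Put
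\[
Q_n=Q_{\eta_n},\qquad Q=Q_\eta,\qquad D_n=(P^{\theta_n'}-P^{\theta_n})/r_n .
\]
By \eqref{duh} and (P2), $\|D_nf\|\le C\|f\|_{C^\sigma}$. By \eqref{duh}, \eqref{weak} and dominated convergence,
\[
D_nf\to Df:=\int_0^1P_{1-t}QP_tf\,\dd t\quad\text{in }L^2,\qquad f\in C^\sigma .
\]
On the other hand, $D_ne_k\to0$ in $H^2$ for every $k$. Functions in $C^s$ can be approximated in $C^\sigma$ by trigonometric polynomials, so
\begin{equation}\label{Dzero}
Df=0,\qquad f\in C^s .
\end{equation}

We now use that a generator commutes with its semigroup, a relation exploited for inference in \cite{HSc}. Subtracting these relations for $\theta_n'$ and $\theta_n$ gives
\[
Q_nP^{\theta_n}f=P^{\theta_n'}Q_nf+D_nL^{\theta_n}f-L^{\theta_n'}D_nf .
\]
Let $f$ be a trigonometric polynomial. The first term on the right tends to $PQf$ in $L^2$, by \eqref{weak}. The second tends to zero, by \eqref{Dzero} and because $L^{\theta_n}f\to Lf\in C^s$ in the norm of $C^\sigma$. The third tends to zero because $D_nf\to0$ in $H^2$. Since $P^{\theta_n}f\to Pf$ in $C^2$, we obtain $Q_nPf\to PQf$ in the norm of $L^2$.

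By Lemma \ref{ljet}, $(\eta_n)$ is therefore a Cauchy sequence in $L^2$. It follows that
\begin{equation}\label{comm}
\|\eta\|=1,\qquad QPf=PQf\quad\text{for all smooth }f .
\end{equation}
The operator $QP$ is bounded on $L^2$, by (P1). We shall show that $QP=0$. By Lemma \ref{ljet}, this contradicts $\|\eta\|=1$.

\medskip
\emph{Step 2: a regular point.} We use the Keldysh theorem \cite[Chapter V]{GK}: if $S$ is self-adjoint, $(S-i)^{-1}$ belongs to a Schatten class of finite order, and $V(S-i)^{-1}$ is compact, then the root vectors of $S+V$ span a dense subspace. With $S=\dv(a\nabla\,\cdot\,)$, it applies both to $L$ and to $L^*$.

Let $\Pi_\lambda$ be the finite rank Riesz projections of $L$. The root vectors of $L$ lie in the range of $P$, and hence in $C^s$. For two eigenvalues $\lambda,\lambda'$, let $H$ be the restriction of $\Pi_\lambda Q$ to the range of $\Pi_{\lambda'}$. By \eqref{Dzero},
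\[
\int_0^1P_{1-t}HP_t\,\dd t=0 .
\]
The left side is a linear function of $H$ on a finite-dimensional space of operators. Its only eigenvalue is $\int_0^1e^{(1-t)\lambda+t\lambda'}\dd t$, which is nonzero by Definition \ref{dreg}(ii). So $H=0$.

Completeness of the root vectors of $L^*$ now gives $Qu=0$ for every root vector $u$ of $L$. These vectors span a dense subspace which is invariant under $P$. Hence $QP=0$, and statement 1 is proved.

\medskip
\emph{Step 3: the class $\Theta_U$.} Here $\eta=0$ on $U$. For $f\in C_c^\infty(U)$, every $L^jf$ belongs to $C_c^\infty(U)$. By \eqref{comm}, $QPL^jf=0$ for all $j\ge0$. These are the derivatives at $t=1$ of the real analytic function $t\mapsto QP_tf$, $t>0$, which therefore vanishes. So $QP$ vanishes on the span of
\[
\{P_tf:\ t\ge0,\ f\in C_c^\infty(U)\},
\]
and it remains to show that this span is dense.

Let $g$ be orthogonal to it. Taking Laplace transforms and continuing analytically, we find that $\Pi_\lambda^*g=0$ on $U$ for each eigenvalue $\lambda$. If $\Pi_\lambda^*g\ne0$, then a suitable power of $L^*-\bar\lambda$ maps it to an eigenfunction of $L^*$ which vanishes on $U$. This is impossible, by unique continuation for second order elliptic operators with real Lipschitz leading coefficients and bounded lower order ones \cite[Section 17.2]{Ho}. Thus $g$ is orthogonal to all root vectors of $L$, and $g=0$. This proves statement 2.

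\subsection{Proof of Theorem \ref{t4}}

The map $\theta'\mapsto P^{\theta'}f_k(x)$ is continuous, by the stability of well-posed nonexplosive martingale problems under locally uniform convergence of the coefficients \cite[Chapter 11]{SV}. Thus \eqref{ls} is an average of bounded $C(\Theta)$-valued functions of the pairs $(Y_{i-1},Y_i)$.

Since the transition density is positive, the invariant probability measure $\pi$ of the chain $(Y_i)$ is unique and ergodic, and it has a positive density. By the ergodic theorem in the separable Banach space $C(\Theta)$, under $P_\pi$ the function \eqref{ls} converges almost surely, uniformly on $\Theta$, to
\[
\theta'\mapsto\text{const}+\sum_k2^{-k}\int(P^{\theta'}f_k-P^\theta f_k)^2\,\dd\pi .
\]
This event is shift invariant, and the law of $Y_1$ is always absolutely continuous with respect to $\pi$. So the convergence holds almost surely for every initial law.

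Every limit point $\theta'$ of $(\widetilde\theta_n)$ minimizes the limiting function, and is therefore an alias of $\theta$. Aliases have the same invariant probability measure. Under either assumption of the theorem, $\theta$ and $\theta'$ are thus admissible for a common measure. Theorem \ref{t1} gives $a'=a$, and both assertions follow by compactness.

\subsection{Proof of Theorem \ref{t5}}

\emph{Statement 1.} By Theorem \ref{t3}, it suffices to bound $E_\mu^\theta\varrho(\widehat\theta_n,\theta)^2$. At the true parameter, each $Z_n^{k,l}(\theta)$ is an average of bounded martingale differences. Hence
\begin{equation}\label{mart}
E_\mu^\theta M_n(\theta)\le CJ^d/n .
\end{equation}

Let $\nu$ be the empirical measure of $Y_0,\ldots,Y_{n-1}$, and let $\mathcal T_J$ be the span of the $e_l$ with $|l|_\infty\le J$. Divide $\TT^d$ into cubes $\mathcal Q$ of side $h=1/(N_0J)$, where the integer $N_0$ depends only on $d$. For $u\in\mathcal T_J$, the Sobolev and Poincar\'e inequalities on each cube give
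\[
\sum_{\mathcal Q}h^d(\operatorname{osc}_{\mathcal Q}u)^2\le C\sum_{j=1}^dh^{2j}\|\nabla^ju\|^2\le CN_0^{-2}\|u\|^2 .
\]
If $N_0$ is large, it follows that $\sum_{\mathcal Q}h^d\inf_{\mathcal Q}|u|^2\ge\frac14\|u\|^2$.

By (P1), the number of visits to a cube dominates a binomial variable with parameters $n-1$ and $ch^d$. By the Chernoff bound, outside an event of probability at most $CJ^d\exp(-cnJ^{-d})$ we have $\nu(\mathcal Q)\ge c'h^d$ for all cubes. Then
\begin{equation}\label{design}
\|u\|\le C\|u\|_{L^2(\nu)},\qquad u\in\mathcal T_J .
\end{equation}

Put $g_k=(P^{\widehat\theta_n}-P^\theta)e_k$ and $z_k^2=\sum_{|l|_\infty\le J}|\int g_k\bar e_l\,\dd\nu|^2$. Each integral here equals $Z_n^{k,l}(\theta)-Z_n^{k,l}(\widehat\theta_n)$. Since $\widehat\theta_n$ is a minimizer, $\sum_kw_kz_k^2\le4M_n(\theta)$.

By (P1), the functions $g_k$ are uniformly bounded in $C^{s+2}$. By the Jackson theorem there are $u_k\in\mathcal T_J$ with $\|g_k-u_k\|_\infty\le CJ^{-s-2}$ and $\|g_k-u_k\|_{C^2}\le CJ^{-s}$. We have
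\[
\|u_k\|_{L^2(\nu)}^2\le\Bigl|\int g_k\bar u_k\,\dd\nu\Bigr|+CJ^{-s-2}\|u_k\|_{L^2(\nu)}\le z_k\|u_k\|+CJ^{-s-2}\|u_k\|_{L^2(\nu)} .
\]
Under \eqref{design} this gives $\|u_k\|\le C(z_k+J^{-s-2})$, and therefore $\|g_k\|_{H^2}\le C(J^2z_k+J^{-s})$. Since $\varrho$ is bounded, \eqref{mart} yields
\[
E_\mu^\theta\varrho(\widehat\theta_n,\theta)^2\le C\bigl(J^{4+d}/n+J^{-2s}+J^de^{-cnJ^{-d}}\bigr)\le Cn^{-2s/(2s+4+d)} .
\]

\medskip
\emph{Statement 2.} Call $\eta=(\alpha,\beta)$ \emph{solenoidal} if $\sum_j\partial_j\alpha^{ij}=0$ for all $i$ and $\dv\beta=0$.

\begin{lem}\label{lsol}
Let $\eta$ be smooth and solenoidal, with $\theta'=\theta_0+\eta\in\Theta(s,M)$. Then the transition densities $p_t$ and $p_t'$ of $\theta_0$ and $\theta'$ satisfy
\[
\|p_1'-p_1\|_{L^2(\TT^d\times\TT^d)}\le C\|\eta\|_{H^{-2}} .
\]
\end{lem}

\begin{proof}
Put $Q=Q_\eta$. Splitting the integral in \eqref{duh} at $1/2$, we get
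\[
(p_1'-p_1)(x,y)=\int_{1/2}^1P_{1-t}'\bigl[Qp_t(\cdot,y)\bigr](x)\,\dd t+\int_{1/2}^1P_{1-t}^*\bigl[Q^*p_t'(x,\cdot)\bigr](y)\,\dd t .
\]
For the first term put $g_t=Qp_t(\cdot,y)$. Multiplication by a $C^2$ function is bounded on $H^{-2}$. So (P1) gives $\|g_t\|_{H^{-2}}+\|\partial_tg_t\|_{H^{-2}}\le C\|\eta\|_{H^{-2}}$. By (P3) and duality, $S=(\lambda-L')^{-1}$ is bounded from $H^{-2}$ to $L^2$. Integration by parts gives
\[
\int_{1/2}^1P'_{1-t}g_t\,\dd t=Sg_1-P'_{1/2}Sg_{1/2}+\int_{1/2}^1P'_{1-t}S(\lambda g_t-\partial_tg_t)\,\dd t .
\]
The $L^2$ norm of the right side is at most $C\|\eta\|_{H^{-2}}$, uniformly in $y$.

Since $\eta$ is solenoidal, $Q^*=Q_{(\alpha,-\beta)}$. Since $\theta_0$ is smooth, the operator $L'^*=L^*+Q^*$, written in nondivergence form, has coefficients bounded in $C^s$. By Schauder estimates, $p_t'(x,\cdot)$ and $\partial_tp_t'(x,\cdot)$ are then bounded in $C^{s+2}$ for $1/2\le t\le1$. The same argument, with $L^*$ in place of $L'$, now bounds the second term.
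\end{proof}

Take a nonzero real $\psi\in C_c^\infty((0,1)^d)$ and put
\[
\alpha^{11}=\beta^1=\partial_2^2\psi,\qquad\alpha^{12}=\alpha^{21}=\beta^2=-\partial_1\partial_2\psi,\qquad\alpha^{22}=\partial_1^2\psi,
\]
with all other entries zero. The pair $\xi=(\alpha,\beta)$ is solenoidal, and both of its components are nonzero. Let $h=n^{-1/(2s+4+d)}$, and place $N\asymp h^{-d}$ disjoint cubes $x_j+(0,h)^d$ inside the given cube. For $\omega\in\{0,1\}^N$ put
\[
\theta_\omega=\theta_0+\eta_\omega,\qquad\eta_\omega(x)=\kappa h^s\sum_{j=1}^N\omega_j\,\xi\Bigl(\frac{x-x_j}h\Bigr).
\]
Then $\|\eta_\omega\|_{C^s}\le C\kappa$ and $\|\eta_\omega\|_\infty\le C\kappa h^s$. So $\theta_\omega\in\Nf_0$ for small $\kappa$ and large $n$. Every entry of $\eta_\omega$ is a second derivative of a function bounded by $C\kappa h^{s+2}$. Hence $\|\eta_\omega\|_{H^{-2}}\le C\kappa h^{s+2}$.

Consider the relative entropy of the law of $(Y_0,\ldots,Y_n)$ under $\theta_\omega$ with respect to its law under $\theta_0$. By (P1), the first transition contributes at most a constant. Each later transition starts from a law with bounded density, and contributes at most $C\|p_1^{\theta_\omega}-p_1^{\theta_0}\|^2_{L^2}$. By Lemma \ref{lsol}, the total is at most
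\[
C+Cn\kappa^2h^{2s+4}\le C+C\kappa^2N .
\]

By the Varshamov--Gilbert lemma, there are at least $2^{N/8}$ sequences $\omega$, including $\omega=0$, with pairwise Hamming distances at least $N/8$. The corresponding diffusion matrices are at pairwise $L^2$ distance at least $c\kappa h^s$, and so are the drifts. For small $\kappa$ and large $n$, the relative entropies are less than $\frac1{16}\log2^{N/8}$. By the Fano inequality \cite[Chapter 2]{Ts}, the maximal error probability of any test between these hypotheses is bounded away from zero. Hence every estimator of $a$, or of $b$, has maximal squared risk at least $c\kappa^2h^{2s}$. This completes the proof.

\end{document}
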